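# Near-Optimal Distance Labels for Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the vertices of any unweighted undirected planar graph on $n$ vertices can be given labels of $\tilde O(n^{1/3})$ bits, so that any two labels determine the exact distance between their vertices. This matches the $\Omega(n^{1/3})$ lower bound of Gavoille, Peleg, Pérennes and Raz (2001). The best previous upper bound was $O(\sqrt n)$. Our bound can be achieved by hub labels. For planar graphs with polynomial integer weights, the same method gives $(1+\varepsilon)$-approximate labels of $\tilde O(\varepsilon^{-1/2})$ bits, which is also optimal up to logarithmic factors. As a consequence, we determine up to logarithmic factors the tradeoff between label size and search overhead of A* on unweighted planar graphs.

## 1. Introduction

A *distance labeling scheme* assigns a bit string to each vertex so that a fixed decoder can compute $d(u,v)$ from the strings of $u$ and $v$ alone. An important special case is a *hub labeling*. There, each vertex stores its distances to a set of vertices, its hubs, and any two vertices have a common hub on a shortest path between them.

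Eden, Indyk and Xu [5] model a feature-based heuristic for A* as a labeling, and ask how large the labels must be for the search to be fast. For general weighted graphs, they show that with $L$-word labels the best achievable number of unnecessarily scanned vertices is about $n/L$. Their main motivating instances, maps with obstacles, are planar. A perfect heuristic for such instances is an exact distance labeling of a planar graph, and the optimal size of these labelings has been open since 2001.

### Previous results

- Gavoille, Peleg, Pérennes and Raz [7] proved that unweighted planar graphs admit exact labels of $O(\sqrt n\log n)$ bits and require $\Omega(n^{1/3})$ bits. Gawrychowski and Uznański [8] improved the upper bound to $O(\sqrt n)$.
- Abboud, Gawrychowski, Mozes and Weimann [2] showed that the known counting technique cannot raise the lower bound polynomially. They also gave $\tilde O(\sqrt k)$-bit labels for $k\times k$ unit-Monge matrices.
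- Rotbart and Weimann [13] recently obtained $\tilde O(n^{1/3})$ bits when only the vertices of *one face* are labeled.
- For $(1+\varepsilon)$-approximate distances in weighted planar graphs, Thorup's labels [15] have $O(\varepsilon^{-1}\log n)$ words. Le [9] raised the question of whether the dependence on $1/\varepsilon$ can be sublinear.

### New results

Graphs are undirected and, without loss of generality, connected. Logarithms are base 2, and $\tilde O$ hides polylogarithmic factors, which we do not optimize.

**Theorem 1.** *Unweighted planar graphs with $n$ vertices and diameter $D$ have exact distance labels of $\tilde O(\min\{n^{1/3},\sqrt D\})$ bits. They also have hub labelings with $\tilde O(\min\{n^{1/3},\sqrt D\})$ hubs per vertex. The hidden factors are powers of $\log n$.*

**Theorem 2.** *Let $0<\varepsilon\le1$. Planar graphs with $n$ vertices and edge lengths in $\{1,\dots,\Lambda\}$ have $(1+\varepsilon)$-approximate distance labels of $\varepsilon^{-1/2}\log^{O(1)}(n\Lambda/\varepsilon)$ bits.*

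The bounds hold for every vertex. The constructions are deterministic and take polynomial time, and the decoder merges two sorted lists. The exponents of $n$, $D$ and $1/\varepsilon$ are optimal (Section 6).

Following [5], the *overhead* of A* is the number of scanned vertices minus the number of vertices on a shortest path, averaged over all source–target pairs.

**Theorem 3.** *Consider labeling heuristics for unweighted $n$-vertex planar graphs.*

1. *There is a consistent heuristic with $\tilde O(n^{1/3})$-bit labels whose overhead is zero when ties are broken toward the smaller heuristic value.*
2. *There is a constant $c>0$ such that, for $1\le B\le cn^{1/3}$, every consistent heuristic with $B$-bit labels has overhead $\Omega(n/B)$ on some such graph, under any tie-breaking rule.*

The beacon heuristic of [5] achieves overhead $\tilde O(n/B)$ under favorable tie-breaking. So beacons are nearly optimal up to about $n^{1/3}$ bits. Then, within a polylogarithmic factor in label size, the optimal overhead falls from $\Omega(n^{2/3})$ to zero.

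### Outline

A planar graph can be separated by $n^{1/3}$ vertices together with shortest paths of length $n^{2/3}$. It therefore suffices to handle distances through a shortest path of length $K$ with $\tilde O(\sqrt K)$ bits. Such a distance has the form $\min_x(u(x)+v(x))$, where $u$ and $v$ are distance functions along the path.

On each dyadic subinterval of the path, we group functions that agree up to an additive constant. Each group serves as a virtual hub. The main step shows that, after a few exceptional members are removed from the groups, every vertex needs only few of these hubs. Section 3 proves this when the derivatives of any two functions cross at most once. Section 4 removes that assumption.

We use three known results. The last is needed only for the statement about hub labelings.

- **(F1)** [11] Given a planar graph, a rooted spanning tree and a vertex set $C$, there are two root paths whose removal leaves at most $2|C|/3$ vertices of $C$ in each component.
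- **(F2)** [16, Theorem 1.8]; see also [3]. A properly edge-colored graph on $N$ vertices with no rainbow cycle (a cycle whose edges have distinct colors) has $O(N\log^2N)$ edges.
- **(F3)** [15, Section 2] In an $n$-vertex planar digraph, each vertex can be assigned $O(\log n)$ directed paths so that, whenever $y$ reaches $z$, some directed $y$–$z$ walk meets a path assigned to both.

## 2. A min-plus labeling problem

Let $K\ge2$ be a power of two and let $[K]=\{0,\dots,K-1\}$. A *window* is a dyadic subinterval of $[K]$. The windows of one size form a *level*.

The *increments* of a function $\phi$ in an interval $I$ are the numbers $\phi(x+1)-\phi(x)$ with $x,x+1\in I$. Zeros are ignored when counting sign changes. Call $\phi:[K]\to\mathbb R$ *cyclically unimodal* if the cyclic sequence consisting of its increments and $\phi(0)-\phi(K-1)$ has at most two sign changes.

A family of real functions on $[K]$, with repetitions allowed, is *facial* if:

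- every member is 1-Lipschitz, meaning that its increments lie in $[-1,1]$; and
- the difference of any two members is cyclically unimodal.

In Sections 2–4, families have at most $N$ members, and $\tilde O$ hides fixed powers of $\log(NK)$.

**Theorem 4.** *Let $U$ and $V$ be facial families on $[K]$. Each member can be given a list of $\tilde O(\sqrt K)$ key–value pairs with the following property. For $u\in U$ and $v\in V$, let $F=\min_x(u(x)+v(x))$, and let $F'$ be the least sum of the two values at a common key. Then $F\le F'<F+2$. If all functions are integer-valued, then $F'=F$.*

Write $\operatorname{osc}_I\phi=\max_I\phi-\min_I\phi$. A *grouping* of a family specifies, for each window $I$, a set of members *marked at $I$* and a partition of the other members into *groups at $I$*. Members $v,w$ of one group must satisfy $\operatorname{osc}_I(v-w)<2$. If the family is integer-valued, they must satisfy $\operatorname{osc}_I(v-w)=0$.

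For any real function $f$, let $x_f(v)$ be the leftmost minimizer of $f+v$. We say that $f$ *exposes* a group at $I$ if some member $v$ of the group has $x_f(v)\in I$.

**Proposition 5.** *Every facial family has a grouping such that:*

1. *each member is marked at $\tilde O(\sqrt K)$ windows, none of which is a singleton;*
2. *for every set $\mathcal I$ of windows, every function $f$ exposes $\tilde O(|\mathcal I|+\sqrt K)$ groups at the windows of $\mathcal I$.*

**Proof of Theorem 4 from Proposition 5.** Take such groupings of $U$ and $V$. For a member $v$ of either family, let $T(v)$ be the set of windows $I$ such that $v$ is marked at every window strictly containing $I$. Each window in $T(v)$ is either $[K]$ or a half of a marked window. Hence $|T(v)|=\tilde O(\sqrt K)$.

The keys are the groups. For a group $\Gamma$ of $V$ at $I$, fix a representative $r\in\Gamma$. Under the key $\Gamma$:

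- a member $v\in\Gamma$ stores $\max_I(v-r)$ if $I\in T(v)$;
- a member $u\in U$ stores $\min_I(u+r)$ if $I\in T(u)$ and $u$ exposes $\Gamma$.

Treat the groups of $U$ symmetrically. By Proposition 5, every list has length $\tilde O(\sqrt K)$.

The two values at a common key satisfy
$$\min_I(u+v)\ \le\ \min_I(u+r)+\max_I(v-r)\ \le\ \min_I(u+v)+\operatorname{osc}_I(v-r).\tag{1}$$
Thus $F'\ge F$.

Let $x$ be the leftmost minimizer of $u+v$. Let $I$ be the largest window containing $x$ at which at least one of $u,v$ is unmarked. It exists because singletons carry no marks, and it lies in $T(u)\cap T(v)$. By symmetry, assume that $v$ is unmarked at $I$. Then $u$ exposes the group of $v$ at $I$, so this group is a common key. Since $x\in I$, inequality (1) gives the required upper bound. ∎

## 3. Families with one sign change

We begin with a lemma in the spirit of the halving and weighted-majority algorithms [12]. It says that, along an increasing chain of sets, the current set usually predicts the adjacent changes.

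**Lemma 6.** *Let $\mathcal A$ be a collection of at most $\mu$ subsets of a finite set $X$, and let $t\ge1$ be an integer. There are sets $\operatorname{Pred}(A)\subseteq X$, for $A\in\mathcal A$, of size at most $8t\log(4\mu)$, with the following property. In every chain $A_1\subseteq\dots\subseteq A_r$ in $\mathcal A$, at most $4|X|/t+2\log\mu$ indices $1<i<r$ satisfy*
$$A_{i+1}\setminus A_{i-1}\not\subseteq\operatorname{Pred}(A_i).$$

**Proof.** Put $\theta=1+1/t$, so that $2\le\theta^t\le4$. For $A\in\mathcal A$, define
$$\Psi(A)=\sum_{B\in\mathcal A,\ B\supseteq A}\theta^{-|B\setminus A|}\in[1,\mu].$$
Let $\Pr_A$ choose $B$ with probability proportional to its term in this sum. Set
$$\operatorname{Up}(A)=\{w\notin A:\Pr_A[w\in B]>1/2\}.$$

The event $|B\setminus A|>t\log(4\mu)$ has probability at most $1/4$. So for each $w\in\operatorname{Up}(A)$, with probability at least $1/4$ we have both $w\in B\setminus A$ and $|B\setminus A|\le t\log(4\mu)$. Summing over $w$ gives $|\operatorname{Up}(A)|\le4t\log(4\mu)$.

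For $A\subseteq A'$ in $\mathcal A$,
$$\Psi(A')=\theta^{|A'\setminus A|}\,\Psi(A)\,\Pr_A[B\supseteq A'].$$
The last factor is at most $1/2$ if $A'\setminus A\not\subseteq\operatorname{Up}(A)$. If this happens at $b$ steps of a chain, then $1\le\Psi(A_r)\le4^{|X|/t}\mu\,2^{-b}$. Hence $b\le2|X|/t+\log\mu$.

The same construction applied to complements gives sets $\operatorname{Down}(A)$ with the same size bound. The inclusion $A_i\setminus A_{i-1}\subseteq\operatorname{Down}(A_i)$ fails at most $2|X|/t+\log\mu$ times. Take $\operatorname{Pred}(A)=\operatorname{Up}(A)\cup\operatorname{Down}(A)$. ∎

In the next lemma, all windows and minimizers are taken inside a fixed window $W$.

**Lemma 7.** *Let $V$ be a family of $N$ 1-Lipschitz functions on $W$. Suppose that the increments of each pairwise difference have at most one sign change. For every integer $t\ge1$, there is a grouping with $\tilde O(|W|t+N^2/t)$ marks in total such that, for every set $\mathcal I$ of windows, every $f$ exposes $\tilde O(|\mathcal I|+N/t)$ groups at the windows of $\mathcal I$.*

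**Proof.** We treat each level separately, at the cost of a logarithmic factor. So fix a level. Its windows are disjoint and ordered from left to right.

**Step 1: an order on $V$.** Sort $V$ lexicographically by increment sequences, breaking ties arbitrarily, and call this order $\prec$. If $w\prec v$, the first nonzero increment of $w-v$, if there is one, is negative. Thus $w-v$ is first nonincreasing and then nondecreasing.

For a window $I=[a,b]$, define the *slope* $s_I(v)=\lfloor v(b)-v(a)\rfloor$. It takes at most $2|I|-1$ values. We claim that if $w\prec v$ and $x_f(v)\in I$, then
$$s_I(w)>s_I(v)\ \Rightarrow\ x_f(w)\le b,\qquad\quad s_I(w)<s_I(v)\ \Rightarrow\ x_f(w)\ge a.\tag{2}$$

Let $\phi=w-v$ and $x=x_f(v)$. The shape of $\phi$ gives $\phi(x)\le\max\{\phi(a),\phi(b)\}$.

In the first case $\phi(b)>\phi(a)$, so $\phi$ is nondecreasing from $b$ on. For $z>b$ we get $\phi(z)\ge\phi(x)$, and hence $(f+w)(z)\ge(f+w)(x)$.

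In the second case $\phi(a)>\phi(b)$, so $\phi$ is nonincreasing up to $a$. For $z<a$ we get $\phi(z)\ge\phi(x)$. Also $(f+v)(z)>(f+v)(x)$, because $x$ is leftmost. Hence $(f+w)(z)>(f+w)(x)$. This proves (2).

**Step 2: the grouping.** The *tile* $(I,s)$ is the set of members with slope $s$ on $I$. The level has at most $2|W|$ nonempty tiles. If a tile has more than $2t$ members, its $2t$-th member in the order $\prec$ is its *pivot*.

Build a balanced binary tree whose leaves are the members of $V$ in order. Each root–leaf path has at most $\ell=\lceil\log N\rceil+1$ nodes. Identify a node with its set of leaves, which is an interval of $\prec$. For an inner node $Q$, let $Q^-$ be its earlier child and $Q^+$ its later child. Define
$$A_Q(I,s)=\{w\in Q^-:s_I(w)\ge s\}.$$
As $I$ ranges over the level and $s$ over the integers, this gives at most $2|W|$ subsets of $Q^-$. If $|Q^-|>t$, let $\operatorname{Pred}_Q$ be given by Lemma 6 for this collection. Otherwise, let $\operatorname{Pred}_Q$ always equal $Q^-$.

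At the window $I$, mark:

- **(M1)** the first $2t$ members of each tile, or all its members if there are fewer;
- **(M2)** every $v$ whose tile contains at least $t$ members $w$ such that $v-w$ is not monotone on $I$;
- **(M3)** all members of $\operatorname{Pred}_Q(A_Q(I,s))\cup\operatorname{Pred}_Q(A_Q(I,s+1))$, for each tile $(I,s)$ that has a pivot and each inner node $Q$ containing that pivot.

Rules (M1) and (M3) create $\tilde O(t)$ marks per tile, so $\tilde O(|W|t)$ in total. A difference $v-w$ is nonmonotone on at most one window of the level, so (M2) marks each member at most $N/t$ times. This gives the claimed number of marks.

The unmarked members of each tile form one group. To check that this is valid, take unmarked $v,v'$ in one tile. By (M1), the tile has more than $2t$ members. By (M2), it therefore contains a member $w$ for which both $v-w$ and $v'-w$ are monotone on $I$. The three slopes agree, so both differences have oscillation less than 1 on $I$. In the integer case both oscillations are 0.

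**Step 3: three kinds of exposed groups.** Fix $f$ and a set $\mathcal I$ of windows of the level. From each exposed group at a window $I\in\mathcal I$, choose one *witness* $v$ with $x_f(v)\in I$. Witnesses at the same window have distinct slopes. A witness is unmarked, so its tile has a pivot $p\prec v$.

Call $v$ *enclosed* if the witnesses at $I$ that come after $p$ include one of smaller slope than $v$ and one of larger slope. In that case, (2) shows that each of the first $2t$ members $w$ of the tile has $x_f(w)\in I$. A given $w$ is counted in this way for at most one tile of the level. So there are at most $N/(2t)$ enclosed witnesses in total.

If $v$ is not enclosed, call it *rising* if all witnesses at $I$ of smaller slope precede $p$. Otherwise call it *falling*. In that case, all witnesses at $I$ of larger slope precede $p$.

Fix one of these two kinds. List the witnesses of that kind at $I$ as $v_1,\dots,v_J$, by increasing slope if rising and by decreasing slope if falling. The corresponding pivots $p_j$ satisfy
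$$v_{j-1}\prec p_j\prec v_j\qquad(1<j\le J).\tag{3}$$

Say that $I$ *splits* an inner node $Q$ if $Q^-$ contains at least one of $v_1,\dots,v_J$ and $Q^+$ contains at least two. Let $\sigma_I$ be the number of nodes that $I$ splits. Then
$$J\le2\ell(\sigma_I+1).\tag{4}$$
To see this, assume $J\ge2$ and consider the subtree of nodes containing at least two of the $v_j$. A node with two children in this subtree is split. So the subtree has at most $\sigma_I+1$ leaves and at most $\ell(\sigma_I+1)$ nodes. Each $v_j$ is the only listed witness in some child of one of these nodes, which proves (4).

**Step 4: few windows split a given node.** Suppose that $I=[a,b]$ splits $Q$. Since $Q^+$ is an interval of $\prec$, by (3) it contains consecutive witnesses $v_{j-1},v_j$, and also $p_j$. Put $s=s_I(v_j)$ in the rising case and $s=s_I(v_j)+1$ in the falling case. Let $A_I=A_Q(I,s)$. Since $p_j\in Q$, rule (M3) marks all of $\operatorname{Pred}_Q(A_I)$ at $I$.

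One of $v_{j-1},v_j$ has slope less than $s$, and the other has slope at least $s$. Both come after every member of $Q^-$. Applying (2) to these two witnesses gives
$$\{w\in Q^-:x_f(w)<a\}\ \subseteq\ A_I\ \subseteq\ \{w\in Q^-:x_f(w)\le b\}.\tag{5}$$

Now let $I_1,\dots,I_r$ be the windows that split $Q$, from left to right, and suppose $r\ge1$. By (5),
$$A_{I_1}\subseteq\dots\subseteq A_{I_r}.$$
Each $I_i$ has a witness $w_i\in Q^-$. It is unmarked at $I_i$, so $w_i\notin\operatorname{Pred}_Q(A_{I_i})$. In particular, $|Q^-|>t$. Since $x_f(w_i)\in I_i$, (5) also gives
$$w_i\in A_{I_{i+1}}\setminus A_{I_{i-1}}\qquad(1<i<r).$$
Lemma 6 now yields
$$r\le2+4|Q^-|/t+2\log(2|W|)=\tilde O(|Q^-|/t).$$

Since $\sum_Q|Q^-|\le\ell N$, we obtain $\sum_{I\in\mathcal I}\sigma_I=\tilde O(N/t)$. Sum (4) over $I\in\mathcal I$ and over both kinds, and add the enclosed witnesses. The total is $\tilde O(|\mathcal I|+N/t)$. ∎

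## 4. General facial families

Two members of a facial family form a *lens* in a window if the increments of their difference have two sign changes in that window. We remove lenses by cutting functions into pieces, as is done for arrangements of pseudo-parabolas [14]. Here cyclic unimodality makes a nearly linear number of cuts sufficient.

**Lemma 8.** *Let $V$ be a facial family with $N$ members. Each member can be assigned a partition of $[K]$ into windows, called its pieces, with $\tilde O(N)$ pieces in total, so that no two members form a lens in a window that is a piece of both.*

**Proof.** Let $\phi_1,\dots,\phi_r$ be differences that form lenses in pairwise disjoint windows $W_1,\dots,W_r$. We first show that they are linearly independent.

After changing its sign if necessary, $\phi_j$ has three increments in $W_j$ with signs $+,-,+$, in this order. By cyclic unimodality, all its negative increments lie between these two positive ones, and its wrap-around increment is nonnegative. Let $[a_j,b_j]\subseteq W_j$ be the smallest interval containing all its negative increments. This interval contains no positive increment, so
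$$\delta_j=\phi_j(a_j)-\phi_j(b_j)>0.$$

The remaining cyclic increments are nonnegative and sum to $\delta_j$. At least one positive increment lies in $W_j$. Consequently, the matrix $m_{ij}=\phi_j(b_i)-\phi_j(a_i)$ satisfies
$$m_{jj}=-\delta_j,\qquad m_{ij}\ge0\quad(i\ne j),\qquad\sum_{i\ne j}m_{ij}<\delta_j.$$
It is strictly diagonally dominant by columns, hence nonsingular. This proves independence.

For each window $W$, choose a maximal matching among the pairs that form a lens in $W$, and give its edges the color $W$. Consider the union of the matchings of one level. It is properly edge-colored. It has no parallel edges and no rainbow cycle, because the differences around a cycle sum to zero. By (F2), it has $O(N\log^2N)$ edges.

The pieces of $v$ are the maximal windows in which $v$ is unmatched. They partition $[K]$, since singletons contain no lenses. Their number is at most one more than the number of windows in which $v$ is matched, so the total is $\tilde O(N)$. By maximality of the matching, two members unmatched in $W$ form no lens in $W$. ∎

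**Proof of Proposition 5.** Let the family have $N$ members. If $N\le\sqrt K$, mark nothing and make every member its own group at every window. Then each $f$ exposes at most $N(1+\log K)$ groups.

Otherwise, let $t=\lceil N/\sqrt K\rceil$ and apply Lemma 8. Let $V_W$ be the set of members having $W$ as a piece. Apply Lemma 7 to each nonempty $V_W$ on $W$, always with this $t$. In addition, mark each member at all windows that strictly contain one of its pieces. Together these choices define a grouping of $V$.

We have $\sum_W|W|=K(1+\log K)$ and $\sum_W|V_W|=\tilde O(N)$. So the number of marks is
$$\tilde O(N)+\sum_W\tilde O\bigl(|W|t+|V_W|N/t\bigr)=\tilde O(N\sqrt K).$$

If the leftmost global minimizer of $f+v$ lies in $W$, it is also the leftmost minimizer on $W$. Each window lies in at most $1+\log K$ windows $W$. So the number of exposed groups at the windows of $\mathcal I$ is at most
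$$\sum_W\tilde O\bigl(|\{I\in\mathcal I:I\subseteq W\}|+|V_W|/t\bigr)=\tilde O(|\mathcal I|+\sqrt K).$$

At least half of the members have at most twice the average number of marks, that is, $\tilde O(\sqrt K)$ marks. Keep the grouping for these members only, which cannot increase the number of exposed groups. Repeat the construction on the other members. After $O(\log N)$ rounds, every member has been handled.

Finally, at each singleton window, erase all marks and put all members in one group. This adds at most $|\mathcal I|$ exposed groups. ∎

This completes the proof of Theorem 4.

## 5. Planar graphs

The next two lemmas use standard ideas. The first rests on the non-alternation of distances to a face, as in [10, 6]. The second is the shortest-path separator decomposition of [11, 15].

**Lemma 9.** *Let $P$ be a shortest path in a planar graph $G$ with positive edge lengths. Let $c_0,\dots,c_{k-1}$ be vertices in order along $P$, called portals, with consecutive portals at distance at most 1. Suppose that every vertex of $P$ is within distance $\rho$ of a portal. Then there are facial families $(f_v^0)_{v\in V(G)}$ and $(f_v^1)_{v\in V(G)}$ on $[K]$, with $K\le2k$, such that*
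$$\Delta(u,v)=\min_{\sigma,\tau\in\{0,1\}}\ \min_x\bigl(f_u^\sigma(x)+f_v^\tau(x)\bigr)$$
*is always at least $d(u,v)$. It is at most $d(u,v)+2\rho$ if some shortest $u$–$v$ path meets $P$. If $G$ is unweighted, the functions are integer-valued.*

**Proof.** Fix an embedding and slit it open along $P$. This replaces $P$ by two copies $P^0,P^1$. Every other edge-end at an inner vertex of $P$ is attached to the copy on its side. Those at the endpoints of $P$ are attached to $P^0$. Join the two copies of the first vertex by an edge of length 1.

The result is a connected plane graph $H$ in which each $P^\sigma$ runs along the boundary of a face. Every walk in $H$ projects to a walk in $G$ that is no longer. Let $v^\sigma$ be the copy of $v$ in $P^\sigma$ if $v\in P$, and let $v^\sigma=v$ otherwise. Define
$$f_v^\sigma(x)=d_H(v^\sigma,c_x^\sigma).$$
These functions are 1-Lipschitz, and projection gives $\Delta(u,v)\ge d(u,v)$.

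Suppose that a shortest $u$–$v$ path meets $P$ first at $p$ and last at $q$. Its initial part lifts to a $u^\sigma$–$p^\sigma$ path, and its final part lifts to a $q^\tau$–$v^\tau$ path, for some $\sigma,\tau$. Take a portal $c_x$ within distance $\rho$ of $p$. Since $P$ is a shortest path,
$$f_u^\sigma(x)\le d(u,p)+\rho,\qquad f_v^\tau(x)\le d(v,q)+d(q,p)+\rho.$$
These bounds sum to $d(u,v)+2\rho$.

It remains to show that $\phi=f_u^\sigma-f_v^\sigma$ is cyclically unimodal. Suppose that four distinct positions $x_1,y_1,x_2,y_2$, in cyclic order, satisfy
$$\max\{\phi(x_1),\phi(x_2)\}<\min\{\phi(y_1),\phi(y_2)\}.\tag{6}$$
Take shortest paths in $H$ from $u^\sigma$ to $c^\sigma_{x_1},c^\sigma_{x_2}$ and from $v^\sigma$ to $c^\sigma_{y_1},c^\sigma_{y_2}$. The four portals alternate on a face, so the path to some $c^\sigma_{x_i}$ meets the path to some $c^\sigma_{y_j}$. Exchanging their tails gives
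$$f_u^\sigma(y_j)+f_v^\sigma(x_i)\le f_u^\sigma(x_i)+f_v^\sigma(y_j).$$
That is, $\phi(y_j)\le\phi(x_i)$, contradicting (6).

It follows that $\phi$ is nondecreasing along both cyclic arcs from a global minimum to a global maximum. Indeed, a decrease on either arc, together with these two extrema, would give (6). So $\phi$ is cyclically unimodal.

Finally, pad the number of positions to a power of two by repeating the last portal. This only adds zero increments. ∎

Fix a root $o$. A *band of width $\lambda$* is the set of vertices whose distance from $o$ lies in a given interval of length $\lambda$.

**Lemma 10.** *Let $C$ be a band of width $\lambda$ in an $n$-vertex planar graph $G$. Each vertex of $C$ can be assigned $O(\log n)$ shortest paths of $G$, each of length at most $\lambda$, so that every path inside $C$ meets a path assigned to both of its endpoints.*

**Proof.** Take a shortest-path tree rooted at $o$. We process connected sets $C'\subseteq C$ recursively, starting with the components of $G[C]$.

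Apply (F1) to $C'$ and intersect the two root paths with $C$. This gives at most two shortest paths of length at most $\lambda$. Assign them to all vertices of $C'$, delete their vertices from $C'$, and recurse on the components that remain. These components avoid the full root paths, so each has at most $2|C'|/3$ vertices. The recursion therefore has depth $O(\log n)$.

A path inside $C$ stays within a single set $C'$ until one of its vertices is deleted. At that point it meets a path assigned to both of its endpoints. ∎

### Proof of Theorem 1

**Labels.** Let $q=\lceil n^{2/3}\rceil$. Classify vertices by their distance from $o$ modulo $q$, and let $S$ be a smallest class. Then $|S|\le n^{1/3}$. Every vertex stores its distances to the vertices of $S$.

The vertices outside $S$ form disjoint bands of width less than $q$. Every path avoiding $S$ lies within one band. Apply Lemma 10 to each band. For each resulting path $P$, apply Lemma 9 with all vertices of $P$ as portals, so that $\rho=0$. Then apply Theorem 4 to each of the four pairs of families. A vertex stores its lists only for the $O(\log n)$ paths assigned to it. Keys from different applications are kept distinct, and each list records whether it belongs to the first or the second family.

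There are polynomially many keys, and all values are integers of magnitude $O(n)$. Each label therefore has $\tilde O(|S|+\sqrt q)=\tilde O(n^{1/3})$ bits.

The decoder returns the least estimate obtained from a vertex of $S$ or from a common key. No estimate is below $d(u,v)$. A shortest $u$–$v$ path meets either $S$ or a path assigned to both $u$ and $v$, so some estimate is exact.

For the bound $\tilde O(\sqrt D)$, take $S=\emptyset$ and use a single band of width $D$.

**Hubs.** First, (F3) gives every vertex of a planar digraph $O(\log^2n)$ *reachability hubs*: whenever $y$ reaches $z$, some common hub lies on a directed $y$–$z$ walk. To obtain them, build a balanced binary search tree on each directed path. For each assigned path, a vertex takes the first path vertex it reaches, the last path vertex that reaches it, and all their search-tree ancestors. This suffices because the lowest common ancestor of two positions lies between them.

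We now replace each key by $O(\log^2n)$ hubs. Consider a group $\Gamma$ of the family $(f_v^\tau)$ at a window $I$, with representative $r$. In the slit graph $H$, there are constants $\alpha_v$ such that
$$d_H(v^\tau,c_x^\tau)=\alpha_v+r(x)\qquad(v\in\Gamma,\ x\in I).\tag{7}$$
Let $H_\Gamma$ be the union of all shortest paths between these pairs, directed toward the portals.

For $z$ on such a path from $v^\tau$, put $\pi(z)=d_H(v^\tau,z)-\alpha_v$. This is well defined. Indeed, if $z$ also lies on a shortest path from $w^\tau$ to $c_y^\tau$, with $w\in\Gamma$ and $y\in I$, then (7) gives
$$d_H(v^\tau,z)-\alpha_v\ \ge\ r(y)-d_H(z,c_y^\tau)\ =\ d_H(w^\tau,z)-\alpha_w.$$
The reverse inequality follows by symmetry. Now $\pi$ increases by 1 along each arc, $\pi(v^\tau)=-\alpha_v$, and $\pi(c_x^\tau)=r(x)$. Hence every directed $v^\tau$–$c_x^\tau$ walk in $H_\Gamma$ is a shortest path of $H$.

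Compute reachability hubs in $H_\Gamma$. A member $v\in\Gamma$ that stores this key takes the hubs of $v^\tau$. A vertex $u$ on the other side that stores this key takes the hubs of $c_x^\tau$, where $x$ minimizes $f_u^\sigma+r$ on $I$. Project all hubs to $G$.

If this key gives the exact distance, then
$$d(u,v)=f_u^\sigma(x)+d_H(c_x^\tau,v^\tau).$$
So a common reachability hub projects to a vertex on a shortest $u$–$v$ path. Adding $S$ to every hub set completes the hub labeling. ∎

### Proof of Theorem 2

We may assume that $\varepsilon$ is a power of $1/2$. For each power of two $\alpha\in[1,2n\Lambda]$, use the bands given by the intervals $[j\alpha,(j+2)\alpha]$, for $j\ge0$. Each vertex lies in at most three of them, and every path of length at most $\alpha$ lies within one. Apply Lemma 10 to each band.

Put $\eta=\varepsilon\alpha/8$. Treat each resulting path separately, subdividing its edges to create portals at distances $0,\eta,2\eta,\dots$ from its first vertex. There are $O(1/\varepsilon)$ portals. Apply Lemma 9 and Theorem 4 with lengths measured in units of $\eta$, so that $\rho=1$. Each vertex stores its name and its lists for its assigned paths. The names handle the case $u=v$.

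No estimate is below $d(u,v)$. At the scale with $\alpha/2<d(u,v)\le\alpha$, some estimate is at most
$$d(u,v)+2\eta+2\eta=d(u,v)+\varepsilon\alpha/2\le(1+\varepsilon)d(u,v).$$

Each vertex stores $O(\log n\log(n\Lambda))$ lists of length $\tilde O(\varepsilon^{-1/2})$. In the original units, every value is a multiple of $\varepsilon/8$ of magnitude $O(n\Lambda)$. So every entry takes $O(\log(n\Lambda/\varepsilon))$ bits. ∎

## 6. Optimality and A*

For completeness, we give a version of the grid construction of [7, 1].

Let $M\in\{0,1\}^{m\times m}$. Take the grid with vertices $(y,x)\in\{0,\dots,m\}^2$, where the row index $y$ increases downward. Vertical edges have length $5m$. Horizontal edges in row $y$ have length $w_y=6(m+1-y)$. If $M_{yx}=1$, add a diagonal from $(y-1,x-1)$ to $(y,x)$ of length $5m+w_y-3$.

For the terminals $a_j=(0,j-1)$ and $b_i=(i,m)$, with $1\le i,j\le m$, we claim that
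$$d(a_j,b_i)=5mi+(m-j+1)w_i-3M_{ij}.\tag{8}$$
This length is attained by going down and then right, using the diagonal at the corner if it is present.

For the lower bound, charge $5m$ for each change of row, and charge the rest of the length to changes of column. A path with $z\ge1$ upward steps stays in rows at most $i+z$. Its length is therefore at least
$$5m(i+2z)+(m-j+1)(w_i-6z-3),$$
which exceeds the right side of (8).

A path with no upward step enters row $i$ exactly once. A column change before that step costs at least $w_i+3$, and one after it costs $w_i$. If the entering step is diagonal, its column change costs $w_i-3$. So the path is shorter than $5mi+(m-j+1)w_i$ only if its first column change is the diagonal into $(i,j)$, and then by at most 3. This proves (8).

Thus the labels of the $2m$ terminals determine $M$, and for some $M$ one of them has $\Omega(m)$ bits. The grid has $O(m^2)$ vertices and diameter $O(m^2)$. Subdividing its edges gives an unweighted graph with $O(m^3)$ vertices and diameter $O(m^2)$. This yields the lower bounds $\Omega(n^{1/3})$ and $\Omega(\sqrt D)$. It also yields $\Omega(\varepsilon^{-1/2})$, since a $(1+\varepsilon)$-approximation determines (8) when $\varepsilon$ is a sufficiently small multiple of $m^{-2}$.

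### Proof of Theorem 3

**Part 1.** Use the heuristic $h=d$ from Theorem 1, which is consistent. In a search from $s$ to $t$, every priority is at least $d(s,t)$, and $s$ has exactly this priority. After a vertex $u\ne t$ of this priority is scanned, a neighbor closer to $t$ has the same priority. By the tie-breaking rule, $h$ then decreases with every scan. So only $d(s,t)+1$ vertices are scanned.

**Part 2.** We use the leaf amplification idea of [5]. Let $m=4(B+1)$. If $c$ is small enough, the subdivided grid has at most $n/2$ vertices. Attach $k=\lfloor n/(4m)\rfloor$ leaves to each terminal. Pad the graph to $n$ vertices with pendant vertices elsewhere.

Consider the $m^2k^2$ pairs $(u,t)$ in which $u$ is a leaf of some $a_j$ and $t$ is a leaf of some $b_i$. Consistency implies $h(u,t)\le d(u,t)$. Call the pair *bad* if $h(u,t)<d(u,t)-2$. By (8), the value of $h$ on a pair that is not bad determines $M_{ij}$.

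Suppose that, for every $M$, at most a tenth of the pairs are bad. By averaging, we can choose one leaf per terminal so that at most $m^2/10$ of the chosen pairs are bad. The $2m$ chosen labels then determine $M$ up to $m^2/10$ errors. The binary entropy of $1/10$ is less than $0.47$, so
$$2^{m^2}\le2^{2m(B+1)}\cdot2^{0.47m^2}=2^{0.97m^2},$$
a contradiction.

Hence, for some $M$, more than $m^2k^2/10$ pairs are bad. Let $(u,t)$ be bad, and let $s$ be any of the other $k-1$ leaves attached to the same terminal as $u$. Then
$$d(s,u)+h(u,t)<d(u,t)=d(s,t).$$
So A* must scan $u$ on the query $(s,t)$ under any tie-breaking rule [4], although $u$ is on no shortest $s$–$t$ path. The overhead is therefore at least
$$\frac{m^2k^2(k-1)}{10n^2}=\Omega(n/B).\qquad∎$$

## References

1. A. Abboud, S. Dahlgaard. Popular conjectures as a barrier for dynamic planar graph algorithms. FOCS 2016.
2. A. Abboud, P. Gawrychowski, S. Mozes, O. Weimann. Near-optimal compression for the planar graph metric. SODA 2018. arXiv:1703.04814.
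3. N. Alon, M. Bucić, L. Sauermann, D. Zakharov, O. Zamir. Essentially tight bounds for rainbow cycles in proper edge-colourings. arXiv:2309.04460.
4. P. Hart, N. Nilsson, B. Raphael. A formal basis for the heuristic determination of minimum cost paths. *IEEE Trans. Systems Science and Cybernetics* 4, 1968.
5. T. Eden, P. Indyk, H. Xu. Embeddings and labeling schemes for A*. ITCS 2022. arXiv:2111.10041.
6. V. Fredslund-Hansen, S. Mozes, O. Weimann. A tight bound for facial distance patterns in planar graphs. arXiv:2608.07187.
7. C. Gavoille, D. Peleg, S. Pérennes, R. Raz. Distance labeling in graphs. SODA 2001; *J. Algorithms* 53:85–112, 2004.
8. P. Gawrychowski, P. Uznański. A note on distance labeling in planar graphs. arXiv:1611.06529.
9. H. Le. Approximate distance oracles for planar graphs with subpolynomial error dependency. SODA 2023. arXiv:2207.05659.
10. J. Li, M. Parter. Planar diameter via metric compression. STOC 2019.
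11. R. Lipton, R. Tarjan. A separator theorem for planar graphs. *SIAM J. Applied Mathematics* 36, 1979.
12. N. Littlestone, M. Warmuth. The weighted majority algorithm. *Information and Computation* 108, 1994.
13. N. Rotbart, O. Weimann. Õptimal facial distance labeling in planar graphs. arXiv:2611.11479.
14. H. Tamaki, T. Tokuyama. How to cut pseudoparabolas into segments. *Discrete & Computational Geometry* 19, 1998.
15. M. Thorup. Compact oracles for reachability and approximate distances in planar digraphs. *J. ACM* 51, 2004.
16. O. Janzer, B. Sudakov. On the Turán number of the hypercube. arXiv:2211.02015.
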